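\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[sc]{titlesec}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheoremstyle{named}{}{}{\itshape}{}{\bfseries}{.}{.5em}{#3}
\theoremstyle{named}
\newtheorem*{namedtheorem}{Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}

\begin{document}

\title{\textsc{Limit groups over right-angled Artin groups are virtually special}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if a group $G$ virtually embeds in a right-angled Artin group, then so does every finitely generated residually $G$ group. It follows that every abelian subgroup of a limit group over an arbitrary RAAG is a virtual retract, and is therefore separable. This strengthens Fruchter's theorem on cyclic subgroups of limit groups over coherent RAAGs, and answers a question of Casals-Ruiz, Duncan and Kazachkov. The main step identifies the limit groups over a RAAG with the finitely generated groups of parametric words over it.
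\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{CDK}, Casals-Ruiz, Duncan and Kazachkov described the limit groups over coherent right-angled Artin groups (RAAGs) and raised several questions about them. One was whether their cyclic subgroups are separable, and Fruchter \cite{Fru} proved that they are. Another, \cite[Question 2]{CDK}, asks for much more: are these groups virtually special, or even virtually compact special? We show that they are virtually special, and that coherence is not needed. The base group may be any group with a finite index subgroup that embeds in a RAAG, and this is what \emph{virtually special} will mean throughout.

\medskip
Over a free group the picture is well understood. Kharlampovich and Myasnikov \cite{KM} embedded every limit group in Lyndon's group of words with parametric exponents \cite{Lyn}, and Wise \cite{Wis21} used the resulting hierarchy to prove virtual specialness. Over a general RAAG, Casals-Ruiz and Kazachkov described solution sets of equations \cite{CK11} and embedded limit groups in graph towers \cite{CK15}. The separability results that we know of need restrictions on the defining graph: Lopez de Gamiz Zearra \cite{Lop} treats Droms RAAGs, and \cite{Fru} rests on the embedding into a $\Z[t]$-completion which \cite{CDK} provides in the coherent case. Our main result has no such restriction, and does not require the group to be \emph{fully} residually $G$.

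\begin{namedtheorem}[Theorem 1]
Let $G$ be a virtually special group. Then every finitely generated residually $G$ group is virtually special. In particular, every limit group over a RAAG is virtually special.
\end{namedtheorem}

The proof goes through the groups $\cP_k(A)$ of parametric words over a RAAG $A$. These consist of functions $\Z^k\to A$ such as $(m,n)\mapsto (a^mb)^nc$; see Subsection \ref{param}.

\begin{namedtheorem}[Theorem 2]
Let $A$ be a RAAG. A finitely generated group is a limit group over $A$ if and only if it embeds in $\cP_k(A)$ for some $k$. Every finitely generated residually $A$ group embeds in a finite direct product of such groups.
\end{namedtheorem}

Together with work of Minasyan \cite{Min}, Theorem 1 gives the following extension of \cite[Theorem 2]{Fru}.

\begin{namedtheorem}[Corollary 3]
Let $G$ be virtually special and let $H$ be a finitely generated residually $G$ group. Then $H$ is linear over $\Z$, and every abelian subgroup of $H$ is finitely generated, a virtual retract, and separable.
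\end{namedtheorem}

We do not generalise \cite[Theorem 1]{Fru}, which concerns completions of groups that need not be virtually special.

\medskip
The word ``compact'' cannot be added to the conclusion of Theorem 1, even over a coherent RAAG. Take a triangle with vertices $a,b,c$, and add vertices $x,y,z$ with links $\{a,b\}$, $\{b,c\}$ and $\{a,c\}$. This graph is chordal. By Britton's lemma, the subgroup of its RAAG generated by $p=ab^{-1}$, $q=bc^{-1}$, $x$, $y$ and $z$ is
\[
\langle p,q,x,y,z \mid [p,q]=[x,p]=[y,q]=[z,pq]=1\rangle .
\]
Each finite index subgroup of this group is a tubular group with three pairwise non-parallel edge groups in a vertex group. Such groups are not cocompactly cubulated \cite{Wis14}.

\medskip
In Section \ref{special} we show that finitely generated groups of parametric words are virtually special. Section \ref{constrained} is the core of the paper. It treats equations over a free group whose unknowns are confined to standard free factors, and shows that finitely many parametric families are Zariski dense in the solution set. The proof is a version of the shortening argument of Rips and Sela \cite{RS,Sel01}. What is new is a way of shortening inside one carefully chosen subtree of the limit tree, so that the constraints survive. In Section \ref{final} we pass from RAAGs to free groups, following Diekert and Muscholl \cite{DM}, and deduce the results above.

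\section{Preliminaries}

\subsection{Notations and conventions}
The free group on a set $\Omega$ is $F(\Omega)$, and $C_G(g)$ is the centraliser of $g$ in $G$. A RAAG $A(\Gamma)$ has a finite defining graph unless we say otherwise. A \emph{standard subgroup} of a RAAG is one generated by a set of vertices. Arcs in trees are always non-degenerate.

\subsection{Virtually special groups and separability}
The class of virtually special groups is closed under subgroups, finite index overgroups and finite direct products. Its members are linear over $\Z$, because RAAGs are \cite{DJ}. A subgroup is a \emph{virtual retract} if it is a retract of a finite index subgroup, and \emph{separable} if it is closed in the profinite topology.

\begin{theorem}[\cite{Min}]\label{vrc}
Every abelian subgroup of a finitely generated virtually special group is a virtual retract. Virtual retracts of residually finite groups are separable.
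\end{theorem}

\subsection{Right-angled Artin groups}
RAAGs are residually torsion-free nilpotent \cite{DK}, hence bi-orderable. So in a RAAG no non-trivial element is conjugate to its inverse, and $g$ and $g^m$ have the same centraliser for $m\neq0$. Reduced words for the same element differ by swaps of adjacent commuting letters. In particular, for $m\ge1$ the endomorphism raising every vertex to the $m$-th power is injective. Therefore every RAAG embeds in some congruence subgroup
\[
\mathrm{SL}_N(\Z,3)=\ker\big(\mathrm{SL}_N(\Z)\to \mathrm{SL}_N(\Z/3)\big).
\]

A non-trivial element is \emph{pure} if it is not a proper power and is conjugate to a cyclically reduced element whose support is not a join. By \cite{Ser}, a cyclically reduced element $z$ is a product of non-zero powers of commuting, cyclically reduced, pure elements $w_1,\dots,w_k$ with disjoint supports, its \emph{pure factors}. Its centraliser is
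\begin{equation}\label{cent}
\langle w_1\rangle\times\dots\times\langle w_k\rangle\times P,
\end{equation}
where $P$ is generated by the vertices adjacent to the whole support of $z$. The pure factors of other elements are defined by conjugation. It follows from (\ref{cent}) that pure elements with a common non-trivial power generate the same subgroup, and that distinct conjugates of a pure element do not commute.

\begin{theorem}[{\cite[Theorem 44]{KK}}]\label{powers}
Let $w_1,\dots,w_k$ be pure elements of a RAAG, no two of which have a common non-trivial power. For all large $n$, the elements $w_1^n,\dots,w_k^n$ are the standard generators of a RAAG, whose defining graph is the commutation graph of $w_1,\dots,w_k$.
\end{theorem}

\subsection{Parametric words}\label{param}

\begin{definition}
For a group $G$, put $\cP_0(G)=G$. Let $\cP_{k+1}(G)$ be the group of functions $\Z^k\times\Z\to G$, under pointwise multiplication, generated by
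\[
(m,n)\mapsto u(m)\qquad\text{and}\qquad (m,n)\mapsto u(m)^n,\qquad u\in\cP_k(G).
\]
A \emph{family} in $G^r$ is a map $\Z^k\to G^r$ whose coordinates lie in $\cP_k(G)$. We use the same word for its image.
\end{definition}

A homomorphism $G\to G'$ induces homomorphisms $\cP_k(G)\to\cP_k(G')$. Given a representation $\lambda:G\to\mathrm{SL}_N(\Z,3)$, we equip $G^r$ with the pull-back of the Zariski topology. Closed sets then satisfy the descending chain condition. Irreducible closed sets also satisfy the ascending chain condition, for reasons of dimension. The next lemma is an instance of Skolem's $p$-adic method.

\begin{lemma}\label{irred}
\begin{enumerate}
\item Let $u_1,\dots,u_l\in G$. A polynomial with rational coefficients in the entries of $\lambda(u_1)^n,\dots,\lambda(u_l)^n$ that vanishes for infinitely many $n\in\Z$ vanishes for all $n$.
\item Every family is irreducible.
\end{enumerate}
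\end{lemma}

\begin{proof}
Since $3^j/j!\to0$ in $\Z_3$, the entries of $\lambda(u)^n=\sum_j\binom nj(\lambda(u)-1)^j$ are power series in $n$ whose coefficients tend to $0$. A non-zero series of this kind has finitely many zeros in $\Z_3$, by Strassmann's theorem. This proves the first claim.

For the second we induct on the number of parameters. Let $f$ be a family, and let $p,p'$ be polynomial functions with $p(f(m,n))\ne0$ and $p'(f(m',n'))\neq0$. The pair $(f(\cdot,n),f(\cdot,n'))$ is a family with fewer parameters, so we may assume that $m=m'$. By the first claim, $pp'$ does not vanish at $f(m,n'')$ for large $n''$.
\end{proof}

\subsection{Limit groups}
A group $H$ is \emph{residually $G$} if each non-trivial element survives under some homomorphism $H\to G$. It is \emph{fully residually $G$} if finitely many non-trivial elements can always be made to survive at once. Linear groups are equationally Noetherian \cite{BMR}. So for virtually special $G$ the \emph{limit groups over $G$} are the finitely generated fully residually $G$ groups; see \cite[Subsection 2.5]{Fru}.

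\section{Parametric words and virtual specialness}\label{special}

We first deal with a single extension of a centraliser, using the canonical completion of Haglund and Wise \cite{HW}. The two lemmas below are close to results of Shepherd \cite{She} and Li \cite{Li}, and we include direct proofs.

\begin{lemma}\label{parabolic}
Let $B$ be a RAAG and let $z\in B$. There are a finite index subgroup $B_z\le B$, a homomorphism $\psi_z$ from $B_z$ to a RAAG $A_z$, and a standard subgroup $P_z\le A_z$, such that $C_B(z)=\psi_z^{-1}(P_z)$.
\end{lemma}

\begin{proof}
Let $V$ be the vertex set of the defining graph, and assume that $z$ is cyclically reduced. In a power of a pure factor $w_i$, no letter can be shuffled across $|V|$ consecutive copies of $w_i$. By (\ref{cent}), edge geodesics between points of $C_B(z)$ therefore stay a bounded distance from $C_B(z)$. A subgroup with this property acts cocompactly on its cubical convex hull \cite{Hag}. Hence $C_B(z)=\pi_1Y$ for a based local isometry from a compact cube complex $Y$ to the Salvetti complex.

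The canonical completion $\widehat Y\supset Y$ is a finite cover of the Salvetti complex. For each $v\in V$, it closes up every maximal non-closed $v$-path of $Y$, including those of length zero, with one new edge. Suppose that $v,w$ are adjacent. Since $Y$ is locally isometrically immersed, either all vertices of a $w$-path in $Y$ have an outgoing $v$-edge in $Y$, or none do. So opposite sides of a square of $\widehat Y$ are either both in $Y$ or both new.

Let $A_z$ have vertex set $V\times\{0,1\}$, with $(v,i)$ adjacent to $(w,j)$ exactly when $v$ is adjacent to $w$. Label a $v$-edge of $\widehat Y$ by $(v,0)$ if it lies in $Y$, and by $(v,1)$ otherwise. This defines $\psi_z$ on $B_z=\pi_1\widehat Y$. A reduced word for $b\in B_z$ traces a loop whose label is a reduced word in $A_z$. Thus $\psi_z(b)$ lies in $P_z=\langle V\times\{0\}\rangle$ if and only if $b\in\pi_1Y$.
\end{proof}

\begin{lemma}\label{extension}
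Let $E$ be virtually special, and let $w\in E$ satisfy $C_E(w^m)=C_E(w)$ for all $m\geq1$. Then $\langle E,t\mid [t,C_E(w)]=1\rangle$ is virtually special.
\end{lemma}

\begin{proof}
Let $E_0$ be a finite index normal subgroup of $E$ contained in a RAAG $B$, and choose $m\ge1$ with $w^m\in E_0$. The group in question is $F(\Omega)\rtimes E$, where $\Omega$ is the $E$-conjugacy class of $w^m$. The set $\Omega$ lies in a finite union $\Omega'$ of $B$-conjugacy classes. In Lemma \ref{parabolic} we may choose conjugate subgroups $B_z$ for conjugate $z$. So some finite index subgroup $B_0\le B$ lies in $B_z$ for all $z\in\Omega'$.

Let $z_1,\dots,z_s$ represent the $B_0$-orbits in $\Omega'$. The inclusion and the maps $\psi_{z_j}$ embed $B_0$ in the RAAG $\widehat B=B\times\prod_jA_{z_j}$. Let $\widehat P_j\le\widehat B$ be the preimage of $P_{z_j}$ under the projection to $A_{z_j}$. It is a standard subgroup, and it meets $B_0$ in $C_{B_0}(z_j)$. Therefore $\Omega'$ embeds $B_0$-equivariantly in $\bigsqcup_j\widehat B/\widehat P_j$, and $F(\Omega)\rtimes(E_0\cap B_0)$ embeds in
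\[
F\Big(\bigsqcup_j\widehat B/\widehat P_j\Big)\rtimes\widehat B=\langle\widehat B,t_1,\dots,t_s\mid[t_j,\widehat P_j]=1\rangle,
\]
which is a RAAG.
\end{proof}

\begin{prop}\label{paramspecial}
If $G$ is virtually special, then so is every finitely generated subgroup of $\cP_k(G)$.
\end{prop}

\begin{proof}
For a group $H$ and a finite subset $U$, let $H[U]$ be the group of functions $\Z\to H$ generated by the constants and the maps $n\mapsto u^n$, $u\in U$. Every finitely generated subgroup of $\cP_{k+1}(G)$ lies in some $H[U]$ with $H\le\cP_k(G)$ finitely generated. By induction, it suffices to show that $H[U]$ is virtually special whenever $H$ is.

We may enlarge $H$ to a wreath product $A^d\rtimes\mathrm{Sym}(d)$ with $A$ a RAAG. Put $B=A^d$, and choose $M\geq1$ with $u^M\in B$ for all $u\in U$. Restriction to the residue classes modulo $M$ embeds $H[U]$ in a product of $M$ copies of $H[\{u^M:u\in U\}]$. So we may assume that $U\subset B$.

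Let $\Theta$ be the set of cyclic subgroups generated by $H$-conjugates of pure factors of elements of $U$. Make it a graph by joining commuting subgroups. The group $B$ acts on $\Theta$ with finitely many orbits, and no edge joins two vertices of the same orbit. Choose generators $w_\theta$ of the subgroups $\theta\in\Theta$ in a $B$-equivariant way, and put $t_\theta(n)=w_\theta^n$. By Theorem \ref{powers}, the functions $t_\theta$ generate a copy of the RAAG $A(\Theta)$ on this possibly infinite graph. This copy is normalised by $H$, and evaluation at $0$ shows that it meets $H$ trivially. Thus $H[U]\le A(\Theta)\rtimes H$, and it remains to treat the finite index subgroup $A(\Theta)\rtimes B$.

We add the $B$-orbits one at a time. Let $\Theta'$ be a union of orbits such that $E=A(\Theta')\rtimes B$ is virtually special, and let $\theta\notin\Theta'$. Comparing presentations gives
\[
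A(\Theta'\cup B\theta)\rtimes B=\langle E,t_\theta\mid[t_\theta,D]=1\rangle,
\]
where $D$ is generated by $C_B(w_\theta)$ and the $t_\eta$ with $\eta\in\Theta'$ adjacent to $\theta$. Clearly $D$ centralises $w_\theta$. Conversely, suppose that $f\in E$ commutes with $w_\theta^m$ for some $m\geq 1$. Then all values of the function $f$ commute with $w_\theta$. So $f$ commutes with $t_\theta$, and $f\in D$ by Britton's lemma. Hence $D=C_E(w_\theta^m)$ for all $m\geq1$, and Lemma \ref{extension} applies.
\end{proof}

\section{Constrained equations and parametric words}\label{constrained}

Fix a RAAG $A$ with vertex set $V$. Let $F=F(V)$, and let $\pi:F\to A$ be the natural map. For $\Delta\subset V$ put $F_\Delta=\langle\Delta\rangle$, and let $\rho_\Delta:F\to F_\Delta$ be the retraction that kills the other generators. Let $\lambda_0$ be the direct sum of a faithful representation of $F$ and one with kernel $\ker\pi$, both into level $3$ congruence subgroups. We topologise the powers of $F$ using
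\[
\lambda=\bigoplus_{\Delta\subset V}\lambda_0\circ\rho_\Delta .
\]
The sets $\{1\}$ and $\ker\pi$ are closed. Each block of $\lambda(\rho_\Delta(g))$ is a block of $\lambda(g)$. So every map built from coordinates and constants by products, inverses and retractions is continuous.

Let $\Phi$ be free on $a_1,\dots,a_r$, and identify $F^r$ with $\Hom(\Phi,F)$. A \emph{condition} on $x\in F^r$ is a requirement
\[
x(h)\in F_\Delta F_{\Delta'},\qquad h\in\Phi,\quad \Delta,\Delta'\subset V.
\]
This includes $x(h)=1$ and $x(h)\in F_\Delta$. A subset of $F^r$ defined by conditions is a \emph{constrained set}. We have $g\in F_\Delta F_{\Delta'}$ if and only if $g=\rho_\Delta(g)\rho_{\Delta\cap\Delta'}(g)^{-1}\rho_{\Delta'}(g)$. Hence constrained sets are closed, and each is defined by finitely many conditions.

\begin{theorem}\label{cover}
Every constrained set is a finite union of closures of families.
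\end{theorem}

The proof occupies the rest of this section.

\subsection{A minimal counterexample}
Suppose that the theorem fails, and let $X\subset F^r$ be a counterexample that is minimal under inclusion. There are countably many families in $X$, and their closures are irreducible by Lemma \ref{irred}. So each of these closures lies in a maximal one. List the maximal ones as $Y_1,Y_2,\dots$, with repetitions allowed. They cover $X$, since points are families.

\begin{lemma}\label{invariance}
Let $\Psi:X\times\Z\to X$ satisfy $\Psi(x,0)=x$. Suppose that each coordinate of $\Psi(x,t)$ is a fixed product of terms $u(x)$ and $u(x)^t$, where the maps $u$ are built from coordinates and constants by products, inverses and retractions. Then $\Psi(Y_i\times\Z)\subset Y_i$ for every $i$.
\end{lemma}

\begin{proof}
Let $Y_i$ be the closure of the family $f$. Then $(m,t)\mapsto\Psi(f(m),t)$ is a family in $X$ that contains $f$. By maximality its closure is $Y_i$. Now use the continuity of $\Psi(\cdot,t)$.
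\end{proof}

Choose $\sigma_n\in X\setminus(Y_1\cup\dots\cup Y_n)$ so as to minimise $\ell_n=\sum_i|\sigma_n(a_i)|$. Then $\ell_n\to\infty$. A proper constrained subset of $X$ is covered by finitely many of the $Y_i$, so the sequence is generic in the following sense.
\begin{itemize}
\item[(G)] A condition satisfied by infinitely many $\sigma_n$ is satisfied by every $x\in X$.
\end{itemize}
We will reach a contradiction by shortening $\sigma_n$ without changing which of the sets $Y_i$ contain it.

Let $L=\Phi/\bigcap_{x\in X}\ker x$, and regard the points of $X$ as homomorphisms $L\to F$. Fix a non-principal ultrafilter. From now on, limits are taken along it, and statements involving $n$ are meant for almost all $n$. Let $\cT$ be the $\mathbb R$-tree obtained as the limit of the Cayley tree of $F$ rescaled by $1/\ell_n$, with base point $o$ given by $1$. The group $\mathbf F$ of sequences $(g_n)$ with $|g_n|=O(\ell_n)$, taken up to equality almost everywhere, acts on $\cT$. By (G), the sequence $(\sigma_n)$ embeds $L$ in $\mathbf F$.

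Let $T$ be the convex hull of $Lo$. It is the union of the $L$-translates of the segments $[o,a_io]$, and the lengths of these $r$ segments add up to $1$. We view cosets $gF_\Delta$ as subtrees of the Cayley tree, and write $\cT_\Delta\subset\cT$ for the limit of $F_\Delta$. We will often use the following standard fact: an arc that lies in the limits of finitely many sequences of subtrees lies in the limit of their intersections.

\subsection{Choosing a subtree}
We choose a closed subtree $R\subset\cT$, an arc $J\subset R\cap T$, and a subgroup $S_x\le F$ for each $x\in X$. Write $L_R$ for the stabiliser of $R$ in $L$. In both cases below, after shrinking and translating $J$ we may assume that it lies in one of the segments $[o,a_io]$.

\medskip
\emph{The periodic case.} Suppose that there is $c_0\in L\setminus\{1\}$ such that the limit of the axes of $\sigma_n(c_0)$ contains an arc $J\subset T$, and the generator $u_n$ of $C_F(\sigma_n(c_0))$ has translation length $o(\ell_n)$. Let $R$ be the limit of these axes.

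If $g\in L$ and $gR\cap R$ contains an arc, then the axes of $u_n$ and of its conjugate by $\sigma_n(g)$ overlap by much more than their translation length. These two elements therefore commute, and so $\sigma_n(g)\in\langle u_n\rangle$. In particular $L_R$ is abelian and acts on $R$ by translations. Let $S_x$ be the maximal cyclic subgroup of $F$ containing $x(L_R)$, with $S_x=1$ if $x(L_R)=1$.

\medskip
\emph{The aperiodic case.} Suppose that there is no such $c_0$. Then $L$ acts on $T$ with trivial arc stabilisers, since a non-trivial element fixing an arc would serve as $c_0$. Moreover, no two elements of $L$ translate along a common line of $T$ by rationally independent amounts. Indeed, they would commute, so their images under $\sigma_n$ would be powers of one element, whose translation length would have to be $o(\ell_n)$.

For an arc $J\subset T$, let $\Delta(J)$ be the intersection of all $\Delta'\subset V$ such that $J\subset g\cT_{\Delta'}$ for some $g\in L$. Choose $J$ so that $\Delta=\Delta(J)$ is minimal. Choose $c_1,\dots,c_p\in L$ and $\Delta_1,\dots,\Delta_p$ with $J\subset c_j\cT_{\Delta_j}$ and $\bigcap_j\Delta_j=\Delta$. For $x\in X$ put
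\[
C_x=\bigcap_j x(c_j)F_{\Delta_j}.
\]
The statement that two of these cosets meet is a condition on $x$, and it holds for $\sigma_n$. By (G) and Helly's theorem for trees, $C_x$ is non-empty. When two cosets $gF_{\Delta'}$ and $g'F_{\Delta''}$ meet, their intersection is $g\rho_{\Delta'}(g^{-1}g')F_{\Delta'\cap\Delta''}$. Hence $C_x=q(x)F_\Delta$ for a map $q$ built from coordinates by products, inverses and retractions. Let
\[
S_x=q(x)F_\Delta\, q(x)^{-1}
\]
be the stabiliser of $C_x$, and let $R$ be the limit of the subtrees $C_{\sigma_n}$.

\begin{lemma}\label{subtree}
In both cases the following hold for all $x\in X$ and $g\in L$.
\begin{enumerate}
\item If $gR\cap R$ contains an arc, then $gR=R$.
\item If $g\cT_{\Delta'}\cap R\cap T$ contains an arc, then $S_x\le x(g)F_{\Delta'}x(g)^{-1}$.
\item $x(L_R)\le S_x$.
\item The group $\mathbf S=\{(s_n)\in\mathbf F: s_n\in S_{\sigma_n}\}$ acts transitively on $R$.
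\end{enumerate}
\end{lemma}

\begin{proof}
In the periodic case only (2) needs an argument. The axis of $u_n$ runs inside $\sigma_n(g)F_{\Delta'}$ for longer than a period, so $u_n$ stabilises this coset. Thus $\sigma_n(g^{-1}hg)\in F_{\Delta'}$ for each $h\in L_R$. By (G), $x(L_R)$ lies in the free factor $x(g)F_{\Delta'}x(g)^{-1}$, and a free factor contains the roots of its elements.

In the aperiodic case, (1) holds because cosets of $F_\Delta$ that meet are equal, and (4) because $S_x$ is transitive on $C_x$. If $J'$ is an arc as in (2), then $\Delta(J')\subset\Delta\cap\Delta'$, so $\Delta\subset\Delta'$ by minimality. By (G) and Helly's theorem, $C_x$ meets $x(g)F_{\Delta'}$. Hence
\[
C_x\subset x(g)F_{\Delta'},
\]
which gives (2). For $h\in L_R$ we have $R\subset hc_j\cT_{\Delta_j}$, so this inclusion applies with $g=hc_j$ and $\Delta'=\Delta_j$. Intersecting over $j$ gives $C_x\subset x(h)C_x$, and (3) follows.
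\end{proof}

\subsection{Modifying a solution along the subtree}
Fix finitely many conditions defining $X$. Let $\mathcal W$ be the finite set of words in $a_1^{\pm1},\dots,a_r^{\pm1}$ consisting of the $a_i$, the words appearing in these conditions and, in the aperiodic case, words for $c_1,\dots,c_p$. Choose a finite subtree $K\subset T$ that contains $wo$ for every suffix $w$ of a word in $\mathcal W$, including the empty suffix. In the periodic case we also ask that $K$ contain $wJ$ for every suffix $w$ of a word for $c_0$.

A \emph{piece} is an intersection $K\cap gR$, with $g\in L$, that contains an arc. By Lemma \ref{subtree}(1), a piece determines the translate $gR$, and distinct pieces share at most a point. For pieces $I,I'$ and a letter $a=a_i^{\pm1}$, draw an arrow $I\xrightarrow{a}I'$ if $aI\cap I'$ contains an arc. This gives a locally finite graph. Let $\cI$ be the component of the piece $I_0=K\cap R$.

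We claim that $\cI$ is finite; the argument is a familiar one for systems of isometries (compare \cite{GLP}). Let $\Lambda_0$ consist of the branch points of $K$ and the endpoints of $K$ and of the trees $K\cap aK$. Only finitely many pieces meet $\Lambda_0$. Suppose that $I\xrightarrow{a}I'$ and that neither piece meets $\Lambda_0$. Then $I\subset a^{-1}K$ and $I'\subset aK$, so $aI=I'$. Thus a connected set of pieces missing $\Lambda_0$ consists of arcs of equal length, and is finite because $K$ has finite length. The claim follows.

Choose a spanning tree of $\cI$. Define $g_I\in L$ by $g_{I_0}=1$ and $g_{I'}=ag_I$ for its arrows, so that $I=K\cap g_IR$. Let $H\le L_R$ be generated by the finitely many elements $g_{I'}^{-1}ag_I$ coming from the arrows of $\cI$. In the periodic case the arcs $wJ$ trace a closed path in $\cI$, so $c_0\in H$ and $H\neq1$.

For each defining condition $x(h)\in F_{\Delta'}F_{\Delta''}$, the reduced word $\sigma_n(h)$ is a word in $\Delta'$ followed by a word in $\Delta''$. So we can choose $m\in[o,ho]$ with
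\begin{equation}\label{mid}
[o,m]\subset\cT_{\Delta'}\qquad\text{and}\qquad[m,ho]\subset h\cT_{\Delta''}.
\end{equation}
Let $\Lambda\subset K$ be a finite set containing $\Lambda_0$, the points $wo$ above, the points $m$, and the endpoints of the pieces in $\cI$. For each arrow $I\xrightarrow{a}I'$ of $\cI$, we also ask that $\Lambda$ contain some pair of points $y\in I$ and $ay\in I'$. Then $K$ is a simplicial tree with vertex set $\Lambda$, and the pieces in $\cI$ are subcomplexes with no common edges. Put
\[
O_0=\{g_I^{-1}y: I\in\cI,\ y\in I\cap\Lambda\},\qquad O=HO_0\subset R\cap T.
\]

\begin{definition}
Let $S\le F$ and let $\varphi:H\to S$ be a homomorphism. A \emph{modification of $\varphi$ in $S$} is a map $d:O\to S$ for which there is a homomorphism $\varphi^d:H\to S$ with
\[
d(hy)=\varphi^d(h)\,d(y)\,\varphi(h)^{-1}\qquad(h\in H,\ y\in O).
\]
A \emph{modification at $x\in X$} is a modification of $x|_H$ in $S_x$.
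\end{definition}

To specify $d$, it suffices to give $\varphi^d$ and the values of $d$ at orbit representatives $y$, subject to $\varphi^d=d(y)\varphi\,d(y)^{-1}$ on the stabiliser of $y$. Modifications compose: if $d'$ modifies $\varphi^d$, then the pointwise product $d'd$ modifies $\varphi$. The pointwise inverse $d^{-1}$ modifies $\varphi^d$.

Let $d$ be a modification at $x$, and put $\varphi=x|_H$. Define $\delta:\Lambda\to F$ as follows. Set $\delta(o)=1$, let $\delta$ be constant across each edge that lies in no piece of $\cI$, and require
\begin{equation}\label{delta}
\delta(y)^{-1}\delta(z)=x(g_I)\,d(g_I^{-1}y)^{-1}d(g_I^{-1}z)\,x(g_I)^{-1}\qquad(I\in\cI,\ y,z\in I\cap\Lambda).
\end{equation}

\begin{lemma}\label{modify}
\begin{enumerate}
\item There is a unique $x^d\in F^r$ such that $\delta(ay)=x^d(a)\delta(y)x(a)^{-1}$ whenever $a$ is a letter and $y,ay\in\Lambda$. Its coordinates are fixed words in those of $x$ and the values of $d$ on $O_0$. If $d\equiv1$, then $x^d=x$.
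\item $x^d\in X$.
\item There is $\kappa\in F$ with $x^d|_H=\kappa\varphi^d\kappa^{-1}$.
\item In the periodic case assume that $\varphi^d$ is non-trivial. Then, in either case, $S_{x^d}=\kappa S_x\kappa^{-1}$, and every modification $d'$ of $\varphi^d$ in $S_x$ satisfies $(x^d)^{\kappa d'\kappa^{-1}}=x^{d'd}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We must set $x^d(a_i)=\delta(a_io)x(a_i)$, and we need to check that
\begin{equation}\label{equiv}
\delta(ay)^{-1}\delta(az)=x(a)\,\delta(y)^{-1}\delta(z)\,x(a)^{-1}
\end{equation}
whenever $y,z,ay,az\in\Lambda$. Since $\cI$ is a whole component, $a$ carries the arcs in which $[y,z]$ meets pieces of $\cI$ exactly onto the corresponding arcs of $[ay,az]$. The endpoints of all these arcs are in $\Lambda$. So we may assume that $y,z\in I$ and $ay,az\in I'$, where $I\xrightarrow{a}I'$. Put $h=g_{I'}^{-1}ag_I$, $y_0=g_I^{-1}y$ and $z_0=g_I^{-1}z$. Then (\ref{equiv}) follows from (\ref{delta}) and the identity
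\[
d(hy_0)^{-1}d(hz_0)=x(h)\,d(y_0)^{-1}d(z_0)\,x(h)^{-1}.
\]

(2) By induction on suffixes, $x^d(w)=\delta(wo)x(w)$ for all $w\in\mathcal W$. Next, let $y,z\in\Lambda$ and suppose that $[y,z]\subset g\cT_{\Delta'}$ with $g\in L$. For each edge of $[y,z]$ that lies in some $I\in\cI$, apply Lemma \ref{subtree}(2) to $g_I^{-1}g$. Together with (\ref{delta}) this gives
\begin{equation}\label{coset}
\delta(y)^{-1}\delta(z)\in x(g)F_{\Delta'}x(g)^{-1}.
\end{equation}
For a defining condition, (\ref{mid}) and (\ref{coset}) now yield
\[
x^d(h)=\delta(m)\cdot\delta(m)^{-1}\delta(ho)\cdot x(h)\in F_{\Delta'}\,x(h)\,F_{\Delta''}=F_{\Delta'}F_{\Delta''}.
\]

(3) By (\ref{delta}) there are elements $\kappa_I$ with $\delta(y)=\kappa_I\,d(g_I^{-1}y)\,x(g_I)^{-1}$ for $y\in I\cap\Lambda$. For an arrow $I\xrightarrow{a}I'$, apply (1) to vertices $y\in I$ and $ay\in I'$. This gives
\[
x^d(a)=\kappa_{I'}\,\varphi^d(g_{I'}^{-1}ag_I)\,\kappa_I^{-1}.
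\]
Put $\kappa=\kappa_{I_0}$. The arrows of the spanning tree show that $\kappa_I=x^d(g_I)\kappa$. The remaining arrows then give (3) on the generators of $H$.

(4) In the periodic case, $\kappa S_x\kappa^{-1}$ is a maximal cyclic subgroup containing the non-trivial group $x^d(H)$, so it is $S_{x^d}$. In the aperiodic case take $y\in I_0\cap\Lambda$. Since $[c_jo,y]\subset c_j\cT_{\Delta_j}$, (\ref{coset}) gives
\[
x^d(c_j)F_{\Delta_j}=\delta(c_jo)x(c_j)F_{\Delta_j}=\delta(y)x(c_j)F_{\Delta_j}.
\]
Hence $C_{x^d}=\delta(y)C_x=\kappa d(y)C_x=\kappa C_x$, and again $S_{x^d}=\kappa S_x\kappa^{-1}$.

It follows that $\kappa d'\kappa^{-1}$ is a modification at $x^d$. Let $\delta'$ be the corresponding function on $\Lambda$. Substituting $\delta(y)=x^d(g_I)\kappa\,d(g_I^{-1}y)\,x(g_I)^{-1}$ shows that $\delta'\delta$ satisfies (\ref{delta}) for $x$ and $d'd$. It is constant across the other edges and is trivial at $o$. This proves the last claim.
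\end{proof}

Call a modification $d$ at $x$ \emph{harmless} if $x$ and $x^d$ belong to exactly the same sets $Y_i$. The next two subsections prove the following statement, one case at a time.

\begin{prop}\label{shrink}
For every $\varepsilon>0$ there are harmless modifications $d_n$ at $\sigma_n$ such that $\mathbf d(y)=(d_n(y))$ lies in $\mathbf S$ for all $y\in O$, and the set $\{\mathbf d(y)y:y\in O_0\}$ has diameter less than $\varepsilon$.
\end{prop}

In both cases we fix a point $b\in R$, and we write $\varphi'(h)$ for the sequence $((\sigma_n|_H)^{d_n}(h))$. Note that
\begin{equation}\label{orbit}
\mathbf d(hy)\,hy=\varphi'(h)\,\mathbf d(y)y .
\end{equation}

\subsection{The periodic case}

\begin{lemma}\label{perharmless}
In the periodic case, a modification $d$ at $x$ is harmless if both $\varphi=x|_H$ and $\varphi^d$ are non-trivial.
\end{lemma}

\begin{proof}
Write $S_x=\langle s\rangle$ and $d(y)=s^{k(y)}$. Then $k(hy)=\chi(h)+k(y)$ for a homomorphism $\chi:H\to\Z$. For any $\xi\in X$ and $s'\in S_\xi$, the map $y\mapsto (s')^{k(y)}$ is a modification at $\xi$, because $S_\xi$ is abelian. By Lemma \ref{modify}, its result is a point $W(\xi,s')\in X$, where $W$ is a fixed tuple of words.

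Choose $h\in H$ with $x(h)=s^M\ne1$, and suppose that $x\in Y_i$. Lemma \ref{invariance}, applied to $\Psi(\xi,t)=W(\xi,\xi(h)^t)$, gives $W(x,s^{Mt})\in Y_i$ for all $t$. By Lemma \ref{irred}(1), $x^d=W(x,s)\in Y_i$. The converse follows by the same argument, since Lemma \ref{modify}(4) recovers $x$ from $x^d$ through the modification $\kappa d^{-1}\kappa^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{shrink} in the periodic case]
The group $H$ is non-trivial, finitely generated and free abelian, and it acts on $R$ by translations. So $H=H'\times H''$, where $H'$ is the stabiliser of every point of $R$. Let the new homomorphism agree with $\sigma_n$ on $H'$ and send each element of a basis of $H''$ to $u_n$. At each orbit representative $y$, use Lemma \ref{subtree}(4) to choose $\mathbf d(y)\in\mathbf S$ with $\mathbf d(y)y=b$. These data define modifications $d_n$, which are harmless by Lemma \ref{perharmless}. The group $\varphi'(H)$ acts trivially on $R$. By (\ref{orbit}), $\mathbf d(y)y=b$ for all $y\in O$.
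\end{proof}

\subsection{The aperiodic case}
We need the following structure theorem, which is Guirardel's relative version of a result of Sela.

\begin{theorem}[{\cite[Proposition 4.3 and Theorem 5.1]{Gui}}]\label{rips}
Let a finitely generated torsion-free group act minimally and non-trivially on an $\mathbb R$-tree, with trivial arc stabilisers. Suppose that the group is freely indecomposable relative to a finite family of elliptic subgroups. Then the tree splits as a graph of actions in which each non-degenerate vertex action is either the action of a finitely generated group on a line with dense orbits, or dual to an arational measured foliation on a compact surface.
\end{theorem}

We also need a form of the surface case of the shortening argument \cite{RS}.

\begin{lemma}\label{surface}
Let $\Sigma$ be a compact connected surface with an arational measured foliation. Mark a non-empty finite set of points, with exactly one on each boundary circle. Let $\gamma_1,\dots,\gamma_k$ be paths between marked points, and let $\eta>0$. There is a product $\tau$ of Dehn twists, along two-sided curves missing $\partial\Sigma$ and the marked points, such that each $\tau(\gamma_i)$ is homotopic relative to its endpoints to a path of transverse measure less than $\eta$.
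\end{lemma}

\begin{proof}
Dehn twists generate a finite index subgroup of the group of mapping classes that fix $\partial\Sigma$ and the marked points. For closed unmarked surfaces this is due to Dehn and Lickorish \cite{Lic}. The general case follows by capping off the boundary and using the Birman exact sequence: pushing a point along a two-sided simple loop is a product of twists, and such loops generate a subgroup of index at most $2$ in the fundamental group. (See also \cite{Stu}.)

Take a transverse arc of measure less than $\eta'$. Since the foliation is minimal, the first return map to this arc cuts $\Sigma$ into finitely many foliated rectangles. Subdivide them along leaves through the marked points. The $1$-skeleton of the resulting cell structure contains $\partial\Sigma$ and has total measure less than $\eta'$.

Choose a spanning forest with exactly one marked point in each component, containing all edges but one of each boundary circle, and collapse it. Then delete edges that separate distinct faces until one face remains. We obtain a cell structure on $\Sigma$ whose vertices are the marked points and whose edges are homotopic to paths of measure less than $3\eta'$.

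The number of edges is now determined by the Euler characteristic. So, up to isotopy and products of twists, there are finitely many such cell structures. Fix representatives, and choose $D$ so that in each of them every $\gamma_i$ is homotopic to a path of at most $D$ edges. The number $D$ does not depend on $\eta'$. If $\tau$ carries a representative to our cell structure, then each $\tau(\gamma_i)$ is homotopic to a path of measure at most $3D\eta'$. Now take $\eta'$ small.
\end{proof}

Take a Grushko decomposition
\[
H=H_1*\dots*H_k*\langle e_1\rangle*\dots*\langle e_l\rangle
\]
relative to the stabilisers of the points of $O$, which form finitely many conjugacy classes. Choose orbit representatives in $O$ so that each non-trivial stabiliser of a representative lies in some $H_j$. We then say that the representative \emph{belongs to} $H_j$. Each $H_j$ is finitely generated, and is freely indecomposable relative to the stabilisers of the representatives that belong to it.

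If $H_j$ fixes a point of $R\cap T$, call that point $b_j$. Since arc stabilisers are trivial, any representative that belongs to $H_j$ equals $b_j$.

Otherwise Theorem \ref{rips} applies to the minimal subtree $T_j\subset R\cap T$ of $H_j$. Lines with dense orbits have been excluded, so all non-degenerate vertex trees are dual to surfaces. Choose a non-empty invariant set $\Omega_j\subset T_j$ with finitely many orbits, containing every point that lies in two of these trees or has non-trivial stabiliser. This is possible because the skeleton of the graph of actions has finite quotient, and non-trivial point stabilisers in a surface group are boundary subgroups. The representatives that belong to $H_j$ lie in $\Omega_j$.

The incidence graph between $\Omega_j$ and the surface trees is a simplicial tree, whose edge stabilisers are trivial or boundary subgroups. The associated graph of spaces $Z_j$ has fundamental group $H_j$. It consists of finitely many foliated surfaces and a possibly disconnected space $U$, which is attached to them along their boundary circles and at finitely many interior points. We mark these interior points and one point on each boundary circle.

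In the universal cover $\widetilde Z_j$, the components $\widetilde U_y$ of the preimage of $U$ are indexed by $y\in\Omega_j$. There is an equivariant map $\widetilde Z_j\to T_j$ that sends $\widetilde U_y$ to $y$ and each lift of a surface to its dual tree. So $\dist(y,z)$ is at most the transverse measure of any path from $\widetilde U_y$ to $\widetilde U_z$.

Fix $b_j\in\Omega_j$. A product $\tau$ of Dehn twists in the surfaces extends to $Z_j$ by the identity on $U$. Let $\widetilde\tau$ be the lift that fixes $\widetilde U_{b_j}$ pointwise. Define $\tau_*\in\mathrm{Aut}(H_j)$ by $\widetilde\tau h=\tau_*(h)\widetilde\tau$, and let $\tau_y\in H_j$ be the deck transformation that agrees with $\widetilde\tau$ on $\widetilde U_y$. Then $\tau_*$ is conjugation by $\tau_y$ on the stabiliser of $y$, and
\begin{equation}\label{cocycle}
(\tau\tau')_y=\tau_*(\tau'_y)\,\tau_y .
\end{equation}

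We call the following modifications of a homomorphism $\varphi:H\to S$ \emph{elementary}. In each of them $s\in S$, the homomorphism $\varphi^d$ agrees with $\varphi$ on the free factors not mentioned, and $d=1$ at the representatives not mentioned.
\begin{itemize}
\item[(E1)] On one $H_j$ put $\varphi^d=s\varphi s^{-1}$, and put $d(y)=s$ at the representatives that belong to $H_j$.
\item[(E2)] For one $j$ put $\varphi^d(e_j)=s\varphi(e_j)$.
\item[(E3)] Put $d(y)=s$ at one representative with trivial stabiliser.
\item[(E4)] For a power $\tau$ of a Dehn twist in $Z_j$, put $\varphi^d=\varphi\circ\tau_*$ on $H_j$, and put $d(y)=\varphi(\tau_y)$ at the representatives that belong to $H_j$.
\end{itemize}

\begin{lemma}\label{aperharmless}
In the aperiodic case, every composite of elementary modifications at $x\in X$ is harmless.
\end{lemma}

\begin{proof}
Let $d$ be elementary. We first show that $x\in Y_i$ implies $x^d\in Y_i$.

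In cases (E1)--(E3), write $s=q(x)zq(x)^{-1}$ with $z\in F_\Delta$. For $\xi\in X$, let $\Psi(\xi,t)$ be the result of the same type of modification at $\xi$, with $q(\xi)z^tq(\xi)^{-1}$ in place of $s$. In case (E4), let $\Psi(\xi,t)$ be the result of the modification at $\xi$ given by $\tau^t$. The homeomorphism $\tau^t$ changes a path by inserting a power of the twisting curve at each crossing. So $(\tau^t)_*(h)$ and $(\tau^t)_y$ are fixed products of elements of $H$ and $t$-th powers of elements of $H$. In every case, Lemma \ref{modify} shows that $\Psi$ satisfies the hypotheses of Lemma \ref{invariance}. Hence $x^d=\Psi(x,1)\in Y_i$.

Inverses of elementary modifications are elementary; for (E4) this uses (\ref{cocycle}). Conjugating $\varphi$, $S$ and $d$ by an element $\kappa$ also preserves elementary modifications. By Lemma \ref{modify}(4), $x$ is therefore obtained from $x^d$ by an elementary modification, so $d$ is harmless. By the same lemma, the result of a composite is reached from $x$ by successive elementary modifications at points of $X$.
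\end{proof}

\begin{proof}[Proof of Proposition \ref{shrink} in the aperiodic case]
Fix a finite generating set of each free factor of $H$, and let $\eta>0$. We arrange that
\begin{equation}\label{goal}
\dist(b,\varphi'(h)b)<\eta\qquad\text{and}\qquad\dist(b,\mathbf d(y)y)<\eta
\end{equation}
for each of these generators $h$ and each representative $y$.

Suppose that $H_j$ has no fixed point. Choose paths in $\widetilde Z_j$ from $\widetilde U_{b_j}$ to $\widetilde U_{hb_j}$ for the generators $h$ of $H_j$, and from $\widetilde U_{b_j}$ to $\widetilde U_y$ for the representatives $y$ that belong to $H_j$. Their projections are homotopic to concatenations of paths in $U$ and paths between marked points in the surfaces. Applying Lemma \ref{surface} in each surface, we find a product of twists $\tau$ with
\[
\dist(b_j,\tau_*(h)b_j)<\eta\qquad\text{and}\qquad\dist(b_j,\tau_yy)<\eta .
\]
Perform the corresponding modifications (E4). By (\ref{cocycle}), their composite replaces $\sigma_n$ by $\sigma_n\circ\tau_*$ on $H_j$ and has $d_n(y)=\sigma_n(\tau_y)$.

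Next, for every $j$, apply (E1) with an element of $\mathbf S$ that takes $b_j$ to $b$. Use (E2) to send each $e_j$ to $1$, and (E3) to move each representative with trivial stabiliser to $b$. The required elements of $\mathbf S$ exist by Lemma \ref{subtree}(3) and (4).

The composite satisfies (\ref{goal}), and it is harmless by Lemma \ref{aperharmless}. By (\ref{orbit}), if $y$ is a representative and $h\in H$ has word length $|h|$, then $\mathbf d(hy)hy$ lies within $(|h|+1)\eta$ of $b$. Since $O_0$ is finite, a small enough $\eta$ gives the result.
\end{proof}

\subsection{The contradiction}

\begin{proof}[Proof of Theorem \ref{cover}]
Take $d_n$ as in Proposition \ref{shrink}, and put $\sigma_n'=\sigma_n^{d_n}$. Then $\sigma_n'\in X\setminus(Y_1\cup\dots\cup Y_n)$. Let $\boldsymbol\delta:\Lambda\to\mathbf F$ be the sequence of the associated functions $\delta$, and consider the map $y\mapsto\boldsymbol\delta(y)y$ from $\Lambda$ to $\cT$.

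This map fixes $o$ and sends $a_io$ to the point $(\sigma'_n(a_i))$. It preserves the distance between the ends of each edge that lies in no piece of $\cI$. By (\ref{delta}), it sends any two vertices of a piece of $\cI$ to points less than $\varepsilon$ apart. Each segment $[o,a_io]$ meets each piece in a connected set, and one of these segments contains the arc $J\subset I_0$. Therefore
\[
\lim\frac1{\ell_n}\sum_i|\sigma_n'(a_i)|\le1-\mathrm{length}(J)+r|\cI|\varepsilon .
\]
For small $\varepsilon$ the right-hand side is less than $1$, which contradicts the choice of $\sigma_n$.
\end{proof}

\section{Limit groups over RAAGs and separability}\label{final}

It remains to convert equations over $A=A(\Gamma)$ into conditions over $F$. This reduction, and the idea of placing each letter at a median position, are due to Diekert and Muscholl \cite{DM}; the reduction is also the starting point of \cite{CK11}. We prove it in the form that we need.

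A \emph{block commutator} is a conjugate of some $[u,u']$ with $u\in F_\Delta$ and $u'\in F_{\Delta'}$, where every vertex of $\Delta$ is adjacent in $\Gamma$ to every vertex of $\Delta'$. Block commutators lie in $\ker\pi$. For $g,g'\in F$, write $g\approx g'$ if $g^{-1}g'$ is a product of block commutators whose number is bounded in terms of $\Gamma$ alone.

\begin{lemma}\label{section}
There is a set-theoretic section $s:A\to F$ of $\pi$ that maps each standard subgroup $\langle\Delta\rangle$ into $F_\Delta$, and satisfies $s(g^{-1})=s(g)^{-1}$ and $s(gh)\approx s(g)s(h)$.
\end{lemma}

\begin{proof}
We induct on the number of edges of $\Gamma$, the case of no edges being trivial. Pick a non-isolated vertex $v$, and let $A'$ be the RAAG obtained by deleting all edges at $v$. Let $s':A'\to F$ be the section given by induction.

The occurrences of letters in a reduced word for $g\in A$ are partially ordered. The order is generated by $c<c'$ whenever $c$ precedes $c'$ and their underlying vertices are equal or non-adjacent. The reduced words for $g$ are the linear extensions of this order. Let $v_1<\dots<v_k$ be the occurrences of $v^{\pm1}$, with signs $\epsilon_1,\dots,\epsilon_k$. For a letter $c$ put
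\[
\lo(c)=\max\{i:v_i\le c\},\qquad \hi(c)=\min\{i:v_i\ge c\},
\]
with values $0$ and $k+1$ respectively if the sets are empty. The \emph{position} of $v_i$ is $i$. The position of any other letter $c$ is $(\lo(c)+\hi(c))/2$, unless this is an integer $i$, in which case it is $i+\epsilon_i/2$.

Position is a non-decreasing function on the partial order. All linear extensions that are sorted by position represent the same element $s_0(g)\in A'$, and $s_0(g^{-1})=s_0(g)^{-1}$. Put $s=s'\circ s_0$. Only the property $s(gh)\approx s(g)s(h)$ needs proof. In a RAAG we can write $g=g_1f$, $h=f^{-1}h_1$ and $gh=g_1h_1$ with no cancellation in these three products. So we may assume that there is no cancellation in $gh$.

Suppose that $g$ has $j$ occurrences of $v^{\pm1}$. For a letter $c$ of $gh$, let $p(c)$ be its position in $gh$. Let $p'(c)$ be its position in $g$, or $j$ plus its position in $h$, as appropriate. Both functions are non-decreasing. They agree on $D^-=\{c:c\le v_j\}$ and on $D^+=\{c:c\ge v_{j+1}\}$, where a set is empty if the letter defining it does not exist.

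We claim that $\lo$, computed in $gh$, takes at most $|V|+1$ values outside $D^-\cup D^+$. Let $c$ lie outside these sets, with $\lo(c)=i\geq1$. Choose an increasing chain from $v_i$ to $c$ in which consecutive letters have equal or non-adjacent vertices. Let $c'$ be its last term in $D^-$, and let $c''$ be the next term. Let $\mu$ be the last letter of $D^-$ with the same vertex as $c'$. Then $\mu$ is comparable with $c''$, and $c''\notin D^-$. So $v_i\le\mu<c''\le c$, and $\lo(c)=\lo(\mu)$. There are at most $|V|$ possibilities for $\mu$, which proves the claim. The same holds for $\hi$. Consequently the pair $(p,p')$ takes boundedly many values with $p\ne p'$.

Sort the letters of $gh$ lexicographically, once by $(p,p')$ and once by $(p',p)$, breaking ties by one fixed linear extension. The two resulting reduced words represent $s_0(gh)$ and $s_0(g)s_0(h)$ in $A'$. The letters with a given value of $(p,p')$ are consecutive in both words, and the letters with $p=p'$ occur in the same order in both. Hence the two words are concatenations of the same boundedly many subwords, in different orders.

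If two of these subwords change order, then their letters are pairwise incomparable. So every vertex of one is adjacent to every vertex of the other, and the commutator of their images under $s'$ is a block commutator. Applying $s'$ and the induction hypothesis gives $s(gh)\approx s(g)s(h)$.
\end{proof}

\begin{namedtheorem}[Theorem 2]
Let $A$ be a RAAG. A finitely generated group is a limit group over $A$ if and only if it embeds in $\cP_k(A)$ for some $k$. Every finitely generated residually $A$ group embeds in a finite direct product of such groups.
\end{namedtheorem}

\begin{proof}
Let $H$ be generated by $h_1,\dots,h_m$. Since $A$ is equationally Noetherian, the subset $\Hom(H,A)\subset A^m$ is cut out by finitely many relators $w$. By Lemma \ref{section} there is $D$ such that, for each $\varphi\in\Hom(H,A)$ and each of these $w$, the element $w(s\varphi(h_1),\dots,s\varphi(h_m))$ is a product of $D$ block commutators, some of which may be trivial.

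Consider the systems of conditions
\[
w(x_1,\dots,x_m)=\prod_{i=1}^D z_{w,i}\,[u_{w,i},u'_{w,i}]\,z_{w,i}^{-1},\qquad u_{w,i}\in F_{\Delta_{w,i}},\quad u'_{w,i}\in F_{\Delta'_{w,i}},
\]
in the unknowns $x_j,z_{w,i},u_{w,i},u'_{w,i}$. There is one system for each choice of pairs $(\Delta_{w,i},\Delta'_{w,i})$ as in the definition of a block commutator. We obtain finitely many constrained sets, and the map $(\pi(x_1),\dots,\pi(x_m))$ sends their union onto $\Hom(H,A)$.

By Theorem \ref{cover}, this union is the union of the closures of finitely many families $f_1,\dots,f_l$. Every value of $f_j$ defines a homomorphism $H\to A$, so $f_j$ defines a homomorphism $\psi_j:H\to\cP_{k_j}(A)$. Since $\ker\pi$ is closed, killing a given element of $H$ defines a closed set. Hence
\begin{equation}\label{kernels}
\text{for each }\varphi\in\Hom(H,A)\text{ there is }j\text{ with }\ker\psi_j\le\ker\varphi .
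\end{equation}
If $H$ is residually $A$, then (\ref{kernels}) shows that $(\psi_1,\dots,\psi_l)$ is injective. If $H$ is fully residually $A$, then some $\psi_j$ is injective. Indeed, otherwise we could pick a non-trivial element in each kernel, and by (\ref{kernels}) every homomorphism to $A$ would kill one of them.

Conversely, let $z_1,\dots,z_l\in\cP_k(A)$ be non-trivial, and topologise $A^l$ using a faithful representation in $\mathrm{SL}_N(\Z,3)$. The family $(z_1,\dots,z_l)$ is irreducible by Lemma \ref{irred}. So it is not covered by the $l$ closed sets on which one coordinate is trivial. Evaluation at a suitable point of $\Z^k$ is therefore a homomorphism $\cP_k(A)\to A$ that kills no $z_j$.
\end{proof}

\begin{namedtheorem}[Theorem 1]
Let $G$ be a virtually special group. Then every finitely generated residually $G$ group is virtually special. In particular, every limit group over a RAAG is virtually special.
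\end{namedtheorem}

\begin{proof}
Let $G_0\le G$ be a subgroup of finite index $d$ that embeds in a RAAG $A$. Let $H$ be finitely generated and residually $G$, and let $H_0$ be the intersection of the subgroups of $H$ of index at most $d$. Then $H_0$ has finite index in $H$, and every homomorphism $H\to G$ maps it into $G_0$. So $H_0$ is finitely generated and residually $A$. By Theorem 2, it embeds in a finite direct product of finitely generated subgroups of groups $\cP_k(A)$. These subgroups are virtually special by Proposition \ref{paramspecial}. Hence so are $H_0$ and $H$.
\end{proof}

\begin{proof}[Proof of Corollary 3]
By Theorem 1, $H$ is virtually special, so it is linear over $\Z$ and residually finite. By Theorem \ref{vrc}, its abelian subgroups are virtual retracts and are separable. A virtual retract of a finitely generated group is finitely generated.
\end{proof}

\end{document}
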